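\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Gen}{\mathit{Gen}}
\newcommand{\Enc}{\mathit{Enc}}
\newcommand{\Dec}{\mathit{Dec}}
\newcommand{\ek}{\mathit{ek}}
\newcommand{\pk}{\mathit{pk}}
\newcommand{\out}{\mathit{out}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hit}{\mathsf{Hit}}
\newcommand{\Lucky}{\mathsf{Lucky}}
\newcommand{\Clique}{\mathsf{Clique}}
\newcommand{\piDIBLL}{\ensuremath{\pi\mathbf{DIBLL}}}

\title{On Key Cycles, Generic Assumptions,\\ and the Limits of Cryptographic Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
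An oracle is constructed relative to which trapdoor permutations exist, but no encryption scheme is circular secure. Whatever the scheme, polynomially many keys which encrypt each other, along with some known plaintexts, can all be efficiently recovered for infinitely many values of the security parameter. Relative to the same oracle, security for key-dependent messages is achievable for any number of keys fixed in advance. Circular security, in its usual form with no a priori bound on the number of keys, thus has no black-box construction from one-way functions, from public-key encryption, from trapdoor permutations, or even from its own one-key version. As a consequence, generic reasoning from these assumptions cannot justify the symbolic view of encryption in the presence of key cycles.
\end{abstract}

\section{Introduction}

In the \emph{symbolic} model of cryptography~\cite{DY83,AG99}, a ciphertext is opaque to anybody who cannot derive its key. In the \emph{computational} model, such a property has to be proved from an assumption, and several calculi have been designed for writing these proofs down~\cite{MRST06,DG22,DFMS26}. One of them is the session-typed calculus \piDIBLL\ of Dal Lago and Giusti~\cite{DG22}. There, the pseudorandomness of a generator is an equation between processes, from which one derives the security of a private-key encryption scheme against eavesdroppers. The derivation is \emph{generic}: it never depends on how the generator is computed. Its authors ask how far the approach extends to more complex experiments.

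A natural goal for this line of work is to recover, from a general assumption such as pseudorandomness, what the symbolic model promises about encryption. Abadi and Rogaway~\cite{AR02} showed that this is possible against passive adversaries, provided that keys do not encrypt each other cyclically. The symbolic model has no such proviso. Removing it calls for \emph{circular} security, or more generally security for \emph{key-dependent messages} (KDM)~\cite{CL01,BRS02,ABHS05}. These notions can be achieved with a random oracle~\cite{BRS02}, or from specific algebraic assumptions such as decisional Diffie--Hellman and learning with errors~\cite{BHHO08,ACPS09}.

Can circular-secure encryption be built from an \emph{arbitrary} pseudorandom generator, or at least from an arbitrary trapdoor permutation? Some semantically secure schemes are known to fail on key cycles~\cite{Rot13,GKW17}, but this does not exclude that every such scheme could be compiled into a better one. The known separations which cover all black-box constructions concern other experiments, in which the plaintext is a highly independent hash of the key~\cite{HH09}, or the random seed of key generation~\cite{HK17}. As far as we know, the question has remained open for the plaintexts which symbolic models actually use, namely the keys themselves.

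We answer it in the negative, for the usual definition in which one scheme must tolerate any polynomial number of keys. More precisely, we give an oracle relative to which trapdoor permutations exist, while \emph{every} encryption scheme, private-key or public-key, succumbs to a key-recovery attack on a large enough clique of keys. Nothing is assumed about the scheme except correctness. Relative to the same oracle, KDM security \emph{is} achievable whenever the number of keys is known before the scheme is chosen. In particular, even one-key circular security does not imply its multi-key version by a relativizing argument. The result is stated in Section~\ref{sec:look}.

The proof revolves around a one-player game, introduced in Section~\ref{sec:stores}, in which a forger repeatedly overwrites an oracle at locations it cannot predict. Section~\ref{sec:properties} proves two facts about it. The value of the game hardly changes when a cryptographic challenge is planted in the oracle, and so it can safely be made public. A large clique of keys, however, cannot be forged, and so the same value reveals the keys of any genuine clique. The oracle is assembled in Section~\ref{sec:oracle}, and Section~\ref{sec:consequences} returns to symbolic and equational reasoning.

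\section{A First Look at Key Cliques}\label{sec:look}

All algorithms are uniform, and PPT$^{\Or}$ stands for probabilistic polynomial time with access to the oracle $\Or$. We write $[N]$ for $\{1,\ldots,N\}$, and logarithms are in base two.

\begin{definition}[Encryption Scheme]
An \emph{encryption scheme} relative to $\Or$ is a triple $\Pi=(\Gen,\Enc,\Dec)$ of PPT$^{\Or}$ algorithms, each receiving the security parameter $1^\lambda$, where $\Dec$ is deterministic. $\Gen$ returns an encryption key $\ek$ and a decryption key $k\in\bits^{\kappa}$, where $\kappa=\kappa(\lambda)\geq1$ is a polynomial. The \emph{correctness error}
\[
\max_{x\in\bits^\kappa}\Pr[\Dec(k,\Enc(\ek,x))\neq x]
\]
must be negligible, the probability being over the coins of $\Gen$ and $\Enc$.
\end{definition}
In a private-key scheme $\ek=k$, while in a public-key scheme $\ek$ is published. Schemes for shorter messages, e.g.\ single bits, are covered by encrypting block by block.

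\begin{definition}[KDM and Circular Security~\cite{BRS02,BHHO08}]\label{def:kdm}
In the \emph{KDM experiment with $m$ keys}, a challenger draws $m$ key pairs and a bit $b$. The adversary, who is given the encryption keys if they are public, adaptively submits requests $(i,\varphi)$, where $\varphi$ is a circuit without oracle gates. It receives an encryption under $\ek_i$ of $\varphi(k_1,\ldots,k_m)$ if $b=1$, and of as many zeros if $b=0$. The scheme is \emph{KDM secure for $m$ keys} if every PPT$^{\Or}$ adversary has negligible advantage in guessing $b$. It is \emph{circular secure} (or \emph{clique secure}) if this holds for every polynomial $m$, when each $\varphi$ is required to return either a constant or one of the keys.
\end{definition}

Our attack works in the more restrictive experiment of Figure~\ref{fig:clique}. The adversary is passive, no key encrypts itself, and all the secret keys have to be found. The last $N$ keys only serve as known plaintexts. Against a public-key scheme the adversary can produce them and their encryptions on its own, so that the clique on $k_1,\ldots,k_N$ is all it needs.

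\begin{figure}[ht]
\begin{align*}
&\Clique_{A,\Pi,N}(\lambda):\\
&\qquad (\ek_j,k_j)\leftarrow\Gen(1^\lambda) && \text{for } j\in[2N]\\
&\qquad c_{ij}\leftarrow\Enc(\ek_i,k_j) && \text{for } i\in[N],\ j\in[2N],\ i\neq j\\
&\qquad K\leftarrow A\big(1^\lambda,(c_{ij})_{i,j},k_{N+1},\ldots,k_{2N}\big)\\
&\qquad \mathbf{return}\ \big(K=(k_1,\ldots,k_N)\big)
\end{align*}
\caption{The Key Recovery Experiment}\label{fig:clique}
\end{figure}

\begin{theorem}[Separation]\label{th:main}
There is an oracle $\Or$ relative to which the following hold.
\begin{enumerate}
\item\label{it:attack} For every encryption scheme $\Pi$ there are a polynomial $N$ and a PPT$^{\Or}$ adversary $A$ such that $\Pr[\Clique_{A,\Pi,N}(\lambda)]$ tends to $1$ along an infinite sequence of values of $\lambda$.
\item\label{it:tdp} There is a family of trapdoor permutations, with domain $\bits^n$, which is one-way against PPT$^{\Or}$ adversaries.
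\item\label{it:kdm} For every polynomial $p$ there is a private-key bit-encryption scheme which is KDM secure for $p(\lambda)$ keys.
\end{enumerate}
\end{theorem}

A first attempt at a proof would be to take a random trapdoor permutation $f$, together with a \emph{breaker} which searches for keys $K_i$ such that $\Dec(K_i,c_{ij})=K_j$. This fails, because ciphertexts need not come from $\Enc$. A scheme could, for example, have special ciphertexts containing a string $y$, which decrypt to the decryption key $k$ itself exactly when $f(k)=y$. The breaker would then invert $f$. Nor can it simply reject dishonest ciphertexts, since its decision to reject may leak just as much.

Our breaker instead reports \emph{how easy it would be to make a solution exist}, by planting values in $f$ at unpredictable locations. In the example this is very easy: one plants $y$ at a random input. The answer is then the same wherever the true preimage lies. The main work is to show that false solutions cannot be planted when the ciphertexts are honest. The reason is that one key of a clique determines all the others. Once the forger has made one key work, a guess of $\kappa$ bits predicts many locations which it still has to overwrite. If there are many more of these than $\kappa$, it will almost certainly miss some.

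\section{Stores and Plantings}\label{sec:stores}

This section and the next deal with finite objects only. Fix integers $t\geq\kappa\geq1$ and $L$, with
\begin{equation}\label{eq:params}
N=16t^2,\qquad \sigma=2N^2t,\qquad L\geq N^4t^3,\qquad \delta=L^{-4}.
\end{equation}
In particular, $N\leq\sigma\leq L$ and $L\geq 2^{16}$. Later, $t$ will be the running time of the scheme under attack, and $L$ will be quasi-polynomial in $t$.

\subsection{Preliminaries}

\begin{definition}[Stores]
Let $H$ be a finite set of \emph{handles}, each with a finite nonempty set of possible \emph{tables}. A \emph{store} $S$ assigns a table to every handle.
\end{definition}

We fix a deterministic procedure $\Dec$ which, given $k\in\bits^\kappa$ and a string $c$, adaptively reads the tables of at most $t$ handles. Its output in the store $S$ is $\Dec^S(k,c)\in\bits^\kappa$, and the set of handles it reads is $I^S(k,c)$.

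\begin{lemma}[Locality]\label{lem:local}
Let $S$ and $S'$ agree outside $X\subseteq H$. If $I^S(k,c)\cap X=\emptyset$, then $\Dec(k,c)$ has the same output and reads the same handles in both stores. Otherwise, $I^S(k,c)\cap I^{S'}(k,c)\cap X\neq\emptyset$.
\end{lemma}
\begin{proof}
The two executions coincide up to and including the first request for a handle in $X$.
\end{proof}

\subsection{The Planting Game}

\begin{definition}[Patches and Plantings]
A \emph{patch} $\pi$ assigns tables to a set of at most $t$ handles, its \emph{domain}. It \emph{meets} a set of handles if its domain does. The store obtained by overwriting $S$ with $\pi$ is $S[\pi]$. A \emph{planting} is a distribution on patches under which each handle belongs to the domain with probability at most $\delta$.
\end{definition}
The new tables are unconstrained, and may depend on the handles at which they land.

A \emph{play} from $S_0$ proceeds in rounds. In round $m$ the forger chooses a planting, a patch $\pi_m$ is drawn from it, and the store becomes $S_m=S_{m-1}[\pi_m]$. A \emph{strategy} is any function from finite sequences of patches to plantings.

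\begin{definition}[Goals and Values]
A \emph{goal} is a set $G$ of stores such that every $S\in G$ has a \emph{certificate}: a set $C$ of at most $\sigma$ handles such that all stores agreeing with $S$ on $C$ are in $G$. Let $v_{G,m}(S)$ be the maximum, over all strategies, of the probability that one of $S_0=S,S_1,\ldots,S_m$ is in $G$. The \emph{value} of $G$ at $S$ is
\[
v_G(S)=\frac1L\sum_{m=0}^{L-1}v_{G,m}(S).
\]
\end{definition}
The maximum is attained, since there are finitely many patches and the set of plantings is compact. Note that $v_G(S)=1$ when $S\in G$.

\subsection{Instances and Their Solutions}

An \emph{entry} is a pair $(i,j)\in[N]\times[2N]$ with $i\neq j$. The $2N-1$ entries with first component $i$ form \emph{row} $i$. Two entries $(i,j)$ and $(i',j')$ are \emph{disjoint} if $\{i,j\}\cap\{i',j'\}=\emptyset$.

\begin{definition}[Instances and Solutions]
An \emph{instance} $z$ consists of a string $c_{ij}$ of length at most $t$ for each entry, of keys $k_{N+1},\ldots,k_{2N}\in\bits^\kappa$, and of a set $W$ of at most $N^4t^3$ handles. A \emph{solution} of $z$ in $S$ is a tuple $K\in(\bits^\kappa)^{2N}$, with $K_j=k_j$ for $j>N$, such that
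\begin{align}
&\Dec^S(K_i,c_{ij})=K_j &&\text{for every entry }(i,j),\label{eq:sol1}\\
&I^S(K_i,c_{ij})\cap I^S(K_{i'},c_{i'j'})\subseteq W &&\text{for all disjoint entries }(i,j),(i',j').\label{eq:sol2}
\end{align}
For $\ell\in[N\kappa]$, let $G(z,\ell)$ be the set of stores in which $z$ has a solution whose $\ell$-th bit is $1$.
\end{definition}
Condition~(\ref{eq:sol2}) says that unrelated decryptions do not consult the same table, apart from a declared list of exceptions. The set $G(z,\ell)$ is a goal: by Lemma~\ref{lem:local}, the handles read while checking~(\ref{eq:sol1}) form a certificate, and there are at most $2N^2t=\sigma$ of them.

\section{Smoothness and Rigidity}\label{sec:properties}

\subsection{Smoothness}

The first property holds for every goal and every store. It will therefore apply to instances chosen maliciously.

\begin{theorem}[Smoothness]\label{th:smooth}
For every goal $G$, store $S$ and planting $\nu$,
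\[
\E_{\pi\leftarrow\nu}\big|v_G(S[\pi])-v_G(S)\big|\leq\frac1L+2\sigma\delta\leq\frac2L .
\]
\end{theorem}
\begin{proof}
Let $\Delta=v_G(S[\pi])-v_G(S)$. The forger may open with $\nu$ and continue optimally, so $\E\,v_{G,m}(S[\pi])\leq v_{G,m+1}(S)$. Averaging over $m$, the sum telescopes:
\[
\E\,\Delta\leq\frac{v_{G,L}(S)-v_{G,0}(S)}{L}\leq\frac1L .
\]
Now fix $m$ and a strategy attaining $v_{G,m}(S)$. In a play of $m$ rounds from $S$, let $C_m$ be a certificate of the first store which lies in $G$, or the empty set if there is none. For a fixed patch $\pi$, use the same strategy from $S[\pi]$, drawing the same patches. At every round the two stores agree outside the domain of $\pi$. So the second play reaches $G$ whenever the first does and $\pi$ does not meet $C_m$. Hence
\[
v_{G,m}(S)-v_{G,m}(S[\pi])\leq\Pr_{C_m}[\pi\text{ meets }C_m].
\]
The distribution of $C_m$ does not depend on $\pi$, so the right-hand side has expectation at most $\sigma\delta$ when $\pi\leftarrow\nu$. Averaging over $m$ gives $\E\max(-\Delta,0)\leq\sigma\delta$. Finally, $|\Delta|=\Delta+2\max(-\Delta,0)$.
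\end{proof}

\subsection{Rigidity}

The second property concerns instances in which no key does much better on the known plaintexts than on the unknown ones.

\begin{definition}[Balanced Solutions]
Let $K^*$ be a solution of $z$ in $S$. For $i\in[N]$ and $k\in\bits^\kappa$, put
\begin{align*}
\alpha(i,k)&=\#\{j>N:\Dec^S(k,c_{ij})=K^*_j\},\\
\beta(i,k)&=\#\{j\leq N,\ j\neq i:\Dec^S(k,c_{ij})=K^*_j\}.
\end{align*}
We call $K^*$ \emph{balanced} if $\alpha(i,k)-\beta(i,k)\leq N/2$ for all $i$ and $k$.
\end{definition}

\begin{theorem}[Rigidity]\label{th:rigid}
Let $K^*$ be a balanced solution of $z$ in $S_0$. For every strategy, the probability that $z$ has a solution other than $K^*$ in one of $S_0,\ldots,S_L$ is at most $1/4$.
\end{theorem}

We first describe some unlikely events, and then show that the forger needs one of them. Let $\Hit$ be the event that one of $\pi_1,\ldots,\pi_L$ meets the set
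\[
W\cup\bigcup_{(i,j)}I^{S_0}(K^*_i,c_{ij}).
\]
Given a round $\tau\in[L]$, a row $a\in[N]$ and a key $k\in\bits^\kappa$, decrypt row $a$ with $k$ in $S_\tau$, and use the resulting keys on the other rows. The handles read in this second step form the set
\[
R(\tau,a,k)=\bigcup_{(i,j):\,i\neq a}I^{S_\tau}\big(\Dec^{S_\tau}(k,c_{ai}),\,c_{ij}\big).
\]
Let $\Lucky$ be the event that, for some $(\tau,a,k)$, at least $2t$ of the patches $\pi_{\tau+1},\ldots,\pi_L$ meet $R(\tau,a,k)$. Theorem~\ref{th:rigid} follows from the next two lemmas.

\begin{lemma}
For every strategy, $\Pr[\Hit\vee\Lucky]\leq1/4$.
\end{lemma}
\begin{proof}
The set defining $\Hit$ is fixed and has at most $2L$ elements, so $\Pr[\Hit]\leq L\cdot2L\cdot\delta=2/L^2$.

Fix $(\tau,a,k)$. The set $R(\tau,a,k)$ has at most $\sigma$ elements and is determined by the first $\tau$ rounds. Each later patch meets it with probability at most $\sigma\delta$, conditionally on everything before it. The probability that at least $2t$ of them do is thus at most
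\[
\binom{L}{2t}(\sigma\delta)^{2t}\leq(L\sigma\delta)^{2t}\leq L^{-4t}.
\]
There are $LN2^\kappa\leq L^{2+t}$ triples, so $\Pr[\Lucky]\leq L^{2-3t}\leq1/L$.
\end{proof}

\begin{lemma}
If $z$ has a solution $K\neq K^*$ in $S_T$ for some $T\leq L$, then $\Hit$ or $\Lucky$ occurs.
\end{lemma}
\begin{proof}
Assume that $\Hit$ does not occur. We proceed in five steps.

\medskip\noindent\emph{Step 1: all secret keys are wrong.}
Suppose that $K_i=K^*_i$ for some $i\in[N]$. No handle in $I^{S_0}(K^*_i,c_{ij})$ has been overwritten, so $K_j=\Dec^{S_T}(K^*_i,c_{ij})=K^*_j$ for all $j\neq i$. This contradicts $K\neq K^*$. Hence $K_i\neq K^*_i$ for every $i\in[N]$.

\medskip\noindent\emph{Step 2: dating the entries.}
For an entry $e=(i,j)$, put $I_e=I^{S_T}(K_i,c_{ij})$. The \emph{date} of $e$ is the last round $m\leq T$ in which $\pi_m$ meets $I_e$, or $0$ if there is none. By Lemma~\ref{lem:local},
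\begin{equation}\label{eq:date}
\Dec^{S_m}(K_i,c_{ij})=K_j\qquad\text{whenever }\mathit{date}(i,j)\leq m\leq T.
\end{equation}
Say that a row is \emph{ripe at $m$} if at least $3N/2$ of its entries have date at most $m$. Every row is ripe at $T$.

We claim that no row $i$ is ripe at $0$. Let $(i,j)$ have date $0$. If $j>N$, then $j$ is counted in $\alpha(i,K_i)$, by~(\ref{eq:date}). If $j\leq N$, then $j$ is \emph{not} counted in $\beta(i,K_i)$, by~(\ref{eq:date}) and Step~1. As $K^*$ is balanced, the number of such entries is at most
\[
\alpha(i,K_i)+N-1-\beta(i,K_i)\leq 3N/2-1 .
\]

\medskip\noindent\emph{Step 3: the first ripe row reveals many keys.}
Let $\tau$ be the first round at which some row is ripe, so that $1\leq\tau\leq T$, and let $a$ be such a row. Let $J$ be the set of all $i\in[N]\setminus\{a\}$ such that $(a,i)$ has date at most $\tau$. Only $N$ entries of row $a$ have second component above $N$, so $|J|\geq N/2$. By~(\ref{eq:date}), $\Dec^{S_\tau}(K_a,c_{ai})=K_i$ for $i\in J$. Therefore
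\begin{equation}\label{eq:predict}
I^{S_\tau}(K_i,c_{ij})\subseteq R(\tau,a,K_a)\qquad\text{for every entry $(i,j)$ with $i\in J$.}
\end{equation}

\medskip\noindent\emph{Step 4: many of the revealed rows are unfinished.}
Take a maximal family of pairwise disjoint entries of date exactly $\tau$. For each entry $e$ in it, $I_e$ contains a handle from the domain of $\pi_\tau$. That domain avoids $W$, so by~(\ref{eq:sol2}) these handles are distinct, and the family has at most $t$ members. Let $Z$ be the set of their indices. Then $|Z|\leq2t$ and, by maximality, every entry of date $\tau$ has an index in $Z$.

A row $i\notin Z$ thus has at most $2t$ entries of date $\tau$. It is not ripe at $\tau-1$, so it has at most $3N/2-1$ entries of smaller date. At least $N/2-2t$ of its $2N-1$ entries then have date greater than $\tau$. Moreover, $|J\setminus Z|\geq N/2-2t$.

We can now greedily choose $2t^2$ pairwise disjoint entries $(i,j)$, each with $i\in J\setminus Z$ and with date greater than $\tau$. Indeed, at each choice fewer than $4t^2$ indices have been used, while $N/2-2t=8t^2-2t>4t^2$. So there is an unused $i\in J\setminus Z$, and an unused $j$ such that $(i,j)$ has date greater than $\tau$.

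\medskip\noindent\emph{Step 5: finishing them takes luck.}
Let $X$ be the union of the domains of $\pi_{\tau+1},\ldots,\pi_T$. The stores $S_\tau$ and $S_T$ agree outside $X$, and $I_e$ meets $X$ for each chosen entry $e=(i,j)$. Lemma~\ref{lem:local} gives a handle
\[
h_e\in I_e\cap I^{S_\tau}(K_i,c_{ij})\cap X .
\]
Since $X\cap W=\emptyset$, these $2t^2$ handles are distinct by~(\ref{eq:sol2}). By~(\ref{eq:predict}), they all belong to $R(\tau,a,K_a)$. A patch overwrites at most $t$ handles, so at least $2t$ patches after round $\tau$ meet that set, and $\Lucky$ occurs.
\end{proof}

\begin{corollary}[Values Reveal Keys]\label{cor:reveal}
Let $K^*$ be a balanced solution of $z$ in $S$. Then $v_{G(z,\ell)}(S)=1$ if the $\ell$-th bit of $K^*$ is $1$, and $v_{G(z,\ell)}(S)\leq1/4$ otherwise.
\end{corollary}
\begin{proof}
In the first case $S\in G(z,\ell)$. In the second, $z$ has a solution other than $K^*$ in every store of $G(z,\ell)$, and Theorem~\ref{th:rigid} applies.
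\end{proof}

\subsection{Honest Instances}

Fix a store $S$. Let $\Gen$ and $\Enc$ be randomized procedures producing ciphertexts of length at most $t$, and having correctness error $\eta$ with respect to $\Dec^S$. A \emph{trial} draws two independent key pairs $(\ek,k)$ and $(\ek',k')$, computes $c\leftarrow\Enc(\ek,k')$, and returns $I^S(k,c)$. An \emph{honest instance} has its keys and ciphertexts drawn as in Figure~\ref{fig:clique}, while $W$ is the union of $M=N^4t^2$ further independent trials. This choice of $W$ is the familiar sampling of likely queries~\cite{IR89,BM09}.

\begin{lemma}\label{lem:honest}
The tuple $(k_1,\ldots,k_{2N})$ is a balanced solution of the honest instance in $S$, except with probability at most $2N^2\eta+2/t+N2^te^{-t^2}$.
\end{lemma}
\begin{proof}
We bound the three ways of failing.
\begin{itemize}
\item The plaintext $k_j$ is independent of the $i$-th key pair when $j\neq i$. So~(\ref{eq:sol1}) fails with probability at most $2N^2\eta$.
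\item Let $p_h$ be the probability that a trial contains $h$, so that $\sum_hp_h\leq t$. The sets read for two disjoint entries are distributed as two independent trials. They share a handle outside $W$ with probability at most
\[
\sum_hp_h^2(1-p_h)^M\leq\sum_h\frac{p_h}{M}\leq\frac tM .
\]
There are at most $2N^4$ pairs of entries, so~(\ref{eq:sol2}) fails with probability at most $2/t$.
\item Fix $i$ and $k$, and condition on the $i$-th key pair. The events $\Dec^S(k,c_{ij})=k_j$, for $j\neq i$, are then independent and equally likely. Thus $\alpha(i,k)-\beta(i,k)$ has mean at most $1$, and is a sum of $2N-1$ independent variables, each ranging over an interval of length $1$. By Hoeffding's inequality it exceeds $N/2$ with probability at most $\exp(-2(N/4)^2/(2N))=e^{-t^2}$. There are at most $N2^t$ pairs $(i,k)$.\qedhere
\end{itemize}
\end{proof}

\section{The Oracle and Its Behaviour}\label{sec:oracle}

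We now define a distribution on oracles, and prove that almost all of them satisfy Theorem~\ref{th:main}.

\subsection{The Construction}

\paragraph{Primitives.}
For every $n\geq1$ draw, uniformly and independently, a permutation $g_n$ of $\bits^n$, a permutation $f_{\pk}$ of $\bits^n$ for each $\pk\in\bits^n$, and a function $F_n:\bits^n\times\bits^n\to\bits$. We arrange these data in tables. There are three kinds of handles \emph{of length $n$}, with $d,x,k\in\bits^n$:
\[
\begin{array}{ll}
\text{handle}&\text{table}\\\hline
(\mathsf{td},d)&\text{the string $g_n(d)$ and the function $y\mapsto f^{-1}_{g_n(d)}(y)$}\\
(\mathsf{in},x)&\text{the function $\pk\mapsto f_{\pk}(x)$}\\
(\mathsf{key},k)&\text{the function $r\mapsto F_n(k,r)$.}
\end{array}
\]
A \emph{primitive query} spells out a handle and asks for one item of its table. We write $P$ for the assignment of tables to all handles. The possible tables of a handle are \emph{all} strings and functions of the displayed format. After a patch, therefore, the tables need not describe permutations or be consistent with each other. The construction below makes sense for every such $P$.

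\paragraph{Stages.}
A \emph{candidate} is a triple of oracle machines, the third deterministic, together with polynomials $\kappa(\lambda)\geq1$ and $t(\lambda)\geq\max(\lambda,\kappa(\lambda))$. At security parameter $\lambda$ each machine is stopped after $t(\lambda)$ steps, whatever the oracle and the other inputs. Decryption results outside $\bits^\kappa$ are replaced by $0^\kappa$, which cannot increase the correctness error. Every encryption scheme is given by some candidate.

List the candidates as $\Pi_1,\Pi_2,\ldots$, each occurring infinitely often. Choose security parameters $\lambda_1,\lambda_2,\ldots$ such that $\lambda_{j+1}>2^{t_j}$, where $t_j$ is the time bound of $\Pi_j$ at $\lambda_j$. \emph{Stage $j$} uses Section~\ref{sec:stores} with the key length of $\Pi_j$ at $\lambda_j$, with the handles of length at most $t_j$, and with
\[
t=t_j,\qquad L=2^{\lceil\log t\rceil^2}.
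\]
A pair $(z,\ell)$ can be written with $O(t^{12})$ bits. We take $\lambda_1$ so large that, at every stage, (\ref{eq:params}) holds and such pairs can be padded to exactly $t^{13}$ bits. The restriction of $P$ to the handles of stage $j$ is a store, denoted $P_j$.

\paragraph{The Breaker.}
For every string $w$, draw an independent \emph{threshold} $\theta_w$ uniformly from $[1/3,2/3]$. The breaker $B$ returns $0$ on all strings other than those of length $t_j^{13}$ which encode a pair $(z,\ell)$ of stage $j$. On these it is defined by induction on $j$.

At parameter $\lambda_j$, the queries of $\Pi_j$ have length at most $t_j$. They can therefore reach $B$ only where it has already been defined. Let $\Dec^S$ be the decryption algorithm of $\Pi_j$ at $\lambda_j$, with primitive queries answered from $S$ and with breaker queries answered by these already fixed values, which do not vary with $S$. If $w$ encodes $(z,\ell)$, we set
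\[
B(w)=1\quad\Longleftrightarrow\quad v_{G(z,\ell)}(P_j)>\theta_w .
\]
The oracle $\Or(P,\theta)$ answers both primitive queries and queries to $B$. By induction, the first $j$ stages of $B$ depend on $P$ only through $P_j$.

\subsection{Key Recovery}

\begin{lemma}\label{lem:attack}
Item~\ref{it:attack} of Theorem~\ref{th:main} holds for $\Or(P,\theta)$, for all $P$ and $\theta$.
\end{lemma}
\begin{proof}
Let $\Pi$ be an encryption scheme, seen as a candidate with time bound $t$, and put $N=16t^2$. The adversary runs $N^4t^2$ trials with keys of its own, and lets $W$ be the set of handles named in the primitive queries of their decryptions. Together with its input, this gives an instance $z$. It then outputs the answers of $B$ on $(z,1),\ldots,(z,N\kappa)$. All this takes polynomial time.

Suppose that $\lambda=\lambda_j$ and $\Pi_j=\Pi$, which happens for infinitely many $j$. Then $z$ is an honest instance for the store $P_j$. The correctness error is negligible, so by Lemma~\ref{lem:honest} the true keys form a balanced solution with probability $1-o(1)$. In that case the answers of $B$ are the bits of $k_1,\ldots,k_N$, by Corollary~\ref{cor:reveal} and because all thresholds lie strictly between $1/4$ and $1$.
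\end{proof}

\subsection{Stability}

All the security claims rest on one property of the oracle. Call a distribution on patches \emph{$n$-spread} if each patch overwrites at most $n$ handles, all of length $n$, and each handle is overwritten with probability at most $n2^{1-n}$.

\begin{lemma}[Stability]\label{lem:stable}
For every polynomial $q$ there is a negligible $\varepsilon$ such that the following holds for all $n$ and $P$. Consider a deterministic procedure which makes at most $q(n)$ queries to $\Or(P,\theta)$, each of length at most $q(n)$, and then outputs an $n$-spread distribution $\nu$. It may be inefficient and depend on $P$, but it has access to $\theta$ only through its queries. Then, with probability at least $1-\varepsilon(n)$ over $\theta$ and $\pi\leftarrow\nu$, the oracle $\Or(P[\pi],\theta)$ gives the same answers to all the queries made.
\end{lemma}
\begin{proof}
We may assume that $n$ is large, and we write $q$ for $q(n)$. The answer to some primitive query changes with probability at most $qn2^{1-n}$.

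Let $j$ be the first stage with $t_j\geq n$. Earlier stages do not depend on handles of length $n$, so $\pi$ leaves them unchanged. Later stages cannot be queried, because $t_{j+1}>2^{t_j}\geq2^n>q$. If $t_j>q$, then stage $j$ cannot be queried either, and we are done.

Otherwise $n\leq t_j\leq q$, and the parameter $L$ of stage $j$ satisfies $n^{\log n}\leq L\leq2^{O(\log^2n)}$. Hence $n2^{1-n}\leq L^{-4}$, and every $n$-spread distribution is a planting. Condition on the thresholds of the earlier stages. This fixes the procedure $\Dec$ of stage $j$, which is the same for $P$ and for $P[\pi]$. Each query $w$ of stage $j$ thus has the same value function $v_w$ in both oracles.

Put $\gamma=L^{-1/2}$, and call $w$ \emph{marginal} if $|v_w(P_j)-\theta_w|\leq\gamma$. When $w$ is asked for the first time, $\theta_w$ is independent of the previous answers. So the procedure asks a marginal query with probability at most $6\gamma q$. Fix any $\theta$ for which it does not. This fixes the queries and the planting $\nu$. The answer to $w$ can now change only if $|v_w(P_j[\pi])-v_w(P_j)|>\gamma$. By Theorem~\ref{th:smooth} and Markov's inequality, this has probability at most $2/(L\gamma)=2\gamma$. For large $n$ we can therefore take
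\[
\varepsilon(n)=qn2^{1-n}+8q\,n^{-(\log n)/2}.\qedhere
\]
\end{proof}

\subsection{Trapdoor Permutations}

The family is the obvious one. The trapdoor is a uniform $d\in\bits^n$ and the public key is $\pk=g_n(d)$. One query evaluates $f_{\pk}$, and one query inverts it given $d$. From now on, adversaries are clocked so as to run in polynomial time with every oracle.

\begin{lemma}\label{lem:tdp}
For every PPT oracle machine $A$, the probability that $A^{\Or(P,\theta)}(\pk,f_{\pk}(x))=x$ is negligible in $n$, when taken over $P$, $\theta$, uniform $d,x\in\bits^n$ and the coins of $A$.
\end{lemma}
\begin{proof}
Let $n\geq2$ and $y=f_{\pk}(x)$. Draw also $d'\neq d$ and $x'\neq x$ uniformly, and put $\omega=(P,d,x,d',x')$. Let $\widehat P$ be the assignment obtained by exchanging the values of $g_n$ at $d$ and $d'$, and the values of $f_{\pk}$ at $x$ and $x'$. The map
\[
\omega\longmapsto\widehat\omega=(\widehat P,d',x',d,x)
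\]
is a measure-preserving involution, and leaves the challenge $(\pk,y)$ unchanged.

The assignments $P$ and $\widehat P$ differ only at $(\mathsf{td},d)$, $(\mathsf{td},d')$, $(\mathsf{in},x)$ and $(\mathsf{in},x')$. Let $\pi_\omega$ be the patch which gives $(\mathsf{td},d')$ and $(\mathsf{in},x')$ their tables from $\widehat P$. Then
\[
P[\pi_\omega]=\widehat P[\pi_{\widehat\omega}],
\]
since both sides follow $P$ at the two unprimed handles and $\widehat P$ at the two primed ones.

Let $u$ and $u^*$ be the outputs of $A(\pk,y)$ with the oracles $\Or(P,\theta)$ and $\Or(P[\pi_\omega],\theta)$ respectively, using the same coins. The involution preserves $u^*$ and exchanges $x$ with $x'$, so $\Pr[u^*=x]=\Pr[u^*=x']$. Given $P$, $d$, $x$ and the coins, the distribution of $\pi_\omega$ is $n$-spread, so $\Pr[u\neq u^*]\leq\varepsilon(n)$ by Lemma~\ref{lem:stable}. Finally, $u$ is computed without reference to $x'$. Hence
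\[
\Pr[u=x]\leq\Pr[u=x']+2\varepsilon(n)\leq\frac1{2^n-1}+2\varepsilon(n).\qedhere
\]
\end{proof}

\subsection{Boundedly Many Keys}

We use the random-oracle scheme of~\cite{BRS02}. The key $k$ is uniform in $\bits^n$, and a bit $x$ is encrypted as $(r,F_n(k,r)\oplus x)$ for a uniform $r\in\bits^n$. Consider the KDM experiment for this scheme with $n$ keys. Let $\mathit{bias}_A(\Or,n)$ be the probability that $A$ outputs $1$ when $b=1$, minus the same probability when $b=0$.

\begin{lemma}\label{lem:kdm}
For every PPT oracle machine $A$, $\E_{P,\theta}\big[\mathit{bias}_A(\Or(P,\theta),n)^2\big]$ is negligible.
\end{lemma}
\begin{proof}
It suffices to show that $|\E\,\mathit{bias}_A|$ is negligible for every $A$. Indeed, let $A'$ first simulate a whole experiment for $A$, with keys and a bit of its own. It then runs $A$ in the actual experiment, and flips the answer if $A$ lost the simulated one. For every oracle, $\mathit{bias}_{A'}=\mathit{bias}_A^2$.

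Assume that $A$ makes exactly $q$ requests. At a cost of at most $(n^2+q^2)2^{-n}$ in each probability, we draw the keys $\vec k$ without repetition, and likewise the strings $r_1,\ldots,r_q$. In the \emph{ideal} experiment, the $m$-th request is answered by $(r_m,c_m)$ for a fresh uniform bit $c_m$. We compare it to the experiment with $b=1$. The case $b=0$ is the same, with every requested circuit replaced by the constant $0$.

Fix $\theta$, the coins of $A$, and all of $P$ except $F_n$. Both experiments are then functions of a uniform element $\omega=(F_n,\vec k,\vec r,\vec c)$ of one finite set. The ideal experiment ignores $\vec k$, and the actual one ignores $\vec c$. Let $(i_m,\varphi_m)$ be the requests in the ideal run on $\omega$. Let $F'_n$ agree with $F_n$, except that
\[
F'_n(k_{i_m},r_m)=c_m\oplus\varphi_m(\vec k)\qquad\text{for }m\in[q].
\]
This change is a patch $\pi$ on the $n$ handles $(\mathsf{key},k_i)$. Call $\omega$ \emph{good} if $\pi$ changes none of the oracle answers in the ideal run. That run is independent of $\vec k$, and the choice of $\vec k$ makes $\pi$ an $n$-spread patch. By Lemma~\ref{lem:stable}, $\omega$ is good with probability at least $1-\varepsilon(n)$, on average over what we have fixed.

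Define $\Psi(\omega)=(F'_n,\vec k,\vec r,\vec u)$, where $u_m=F_n(k_{i_m},r_m)$ records the overwritten value. If $\omega$ is good, induction on the steps of $A$ shows that the actual run on $\Psi(\omega)$ is identical to the ideal run on $\omega$. In particular $\Psi(\omega)$ determines all the $i_m$ and $c_m$, and then $F_n$ by means of $\vec u$. So $\Psi$ is injective on good elements. For either output $o\in\bits$, this gives
\[
\Pr[\text{the actual run outputs }o]\geq\Pr[\text{the ideal run outputs }o]-\Pr[\omega\text{ is not good}].
\]
After averaging, the output distributions for $b=1$ and for $b=0$ are both negligibly close to the ideal one.
\end{proof}

\subsection{Fixing the Oracle}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix an adversary. Let $X_n(P,\theta)$ be either its probability of inverting the trapdoor permutation or its squared bias. By Lemmas~\ref{lem:tdp} and~\ref{lem:kdm}, $\E X_n\leq\mu(n)$ for a positive negligible $\mu$. Markov's inequality gives $\Pr[X_n>n^2\mu(n)]\leq n^{-2}$, so by the Borel--Cantelli lemma $X_n$ is almost surely negligible. As there are countably many adversaries, some pair $(P,\theta)$ works for all of them. Let $\Or=\Or(P,\theta)$.

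Item~\ref{it:tdp} holds by this choice. For Item~\ref{it:kdm} we may assume that $p$ has natural coefficients, and we run the scheme of Lemma~\ref{lem:kdm} with $n=\lambda+p(\lambda)$. Item~\ref{it:attack} is Lemma~\ref{lem:attack}.
\end{proof}

\section{Consequences for Cryptographic Proofs}\label{sec:consequences}

From now on $\Or$ is the oracle of Theorem~\ref{th:main}. The standard constructions of pseudorandom generators, pseudorandom functions and semantically secure public-key encryption from trapdoor permutations relativize~\cite{Gol01}, so all these primitives exist relative to $\Or$.

\begin{corollary}[No Generic Construction]\label{cor:bb}
No encryption scheme is circular secure relative to $\Or$. Hence there is no relativizing construction, and no fully black-box construction, of circular-secure private-key or public-key encryption from trapdoor permutations. This remains so if one-key KDM-secure private-key encryption is assumed as well.
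\end{corollary}
\begin{proof}
Given $\Pi$, take $N$ and $A$ from Item~\ref{it:attack}. In the KDM experiment with $N$ keys, draw $k_{N+1},\ldots,k_{2N}$ privately and request the ciphertexts of Figure~\ref{fig:clique}. Request also an encryption $c$ of a uniform constant $x\in\bits^\kappa$ under the first key. Run $A$, and output $1$ if the first key it returns decrypts $c$ to $x$. When $b=1$, this happens with probability tending to $1$ along an infinite sequence. When $b=0$ the ciphertexts are independent of $x$, and it happens with probability at most $1/2$. The remaining claims follow from Items~\ref{it:tdp} and~\ref{it:kdm}, since a fully black-box construction is valid relative to every oracle~\cite{RTV04}.
\end{proof}

Now consider, for $b\in\bits$, the symbolic expression
\[
M^b_N=\Big(\big(\{\mathsf{K}_j\}_{\mathsf{K}_i}\big)_{i\in[N],\,j\in[2N],\,i\neq j},\ \ \mathsf{K}_{N+1},\ldots,\mathsf{K}_{2N},\ \ \{b\}_{\mathsf{K}_1}\Big).
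\]
A symbolic adversary obtains $\mathsf{K}_{N+1},\ldots,\mathsf{K}_{2N}$, and these open nothing. So $M^0_N$ and $M^1_N$ have the same pattern, and are equivalent in the sense of Abadi and Rogaway~\cite{AR02}. To interpret them with a scheme $\Pi$, one draws the keys with $\Gen$ and the ciphertexts with $\Enc$, representing $b$ by $b^\kappa$.

\begin{corollary}[Failure of Computational Soundness]\label{cor:symb}
Relative to $\Or$, for every encryption scheme there is a polynomial $N$ such that the interpretations of $M^0_{N(\lambda)}$ and $M^1_{N(\lambda)}$ are distinguishable in PPT$^{\Or}$, with advantage tending to $1$ along an infinite sequence.
\end{corollary}
\begin{proof}
Recover $k_1$ by Item~\ref{it:attack}, and decrypt the last component.
\end{proof}

Finally, we return to \piDIBLL~\cite{DG22}. The calculus is parametric in a set of function symbols, each computed by a PPT algorithm within a declared polynomial cost. Let us allow these to be PPT$^{\Or}$ algorithms. The Polytime Soundness theorem of~\cite{DG22} bounds the cost of reducing a typable process by a polynomial, using only the declared cost of each symbol. A context which receives a string is therefore a PPT$^{\Or}$ test on that string. If $G$ is pseudorandom relative to $\Or$, the processes which output a pseudorandom and a random string are then observationally equivalent:
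\begin{equation}\label{eq:prg}
\mathit{OUTPR}_G\cong\mathit{OUTR}.
\end{equation}
On the other hand, take any encryption scheme, and let $\mathit{msg}_b$ sample the interpretation of $M^b_N$, padded to a fixed polynomial length, with $N$ as in Corollary~\ref{cor:symb}. The equation
\begin{equation}\label{eq:clique}
\mathtt{let}\ z=\mathit{msg}_0()\ \mathtt{in}\ [\out\leftarrow z]
\ \cong\
\mathtt{let}\ z=\mathit{msg}_1()\ \mathtt{in}\ [\out\leftarrow z]
\end{equation}
is refuted by the context which reads $\out$ and applies the distinguisher as a function symbol. So no proof system whose rules remain sound relative to every oracle derives~(\ref{eq:clique}) from~(\ref{eq:prg}), however the scheme is built from $G$. This covers any combination of statistical steps, black-box reductions and hybrid arguments.

\section{Conclusion}

\paragraph{Contributions.}
We have proved that circular security cannot be based on trapdoor permutations by relativizing techniques, nor on anything which they imply by such techniques. The attack recovers all keys, and applies to every correct scheme. Relative to our oracle, the order of quantifiers decides the matter: every polynomial number of keys is tolerated by some scheme, and no scheme tolerates them all.

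\paragraph{Future Work.}
The attack needs a clique whose size depends on the scheme, and it succeeds infinitely often, which is what the standard definitions of security require of an attack. It leaves open whether one-way functions yield circular security for a \emph{fixed} number of keys, and in particular one-key circular-secure bit encryption. For the same reason, Corollary~\ref{cor:symb} concerns expressions of polynomial size, rather than a single fixed expression. By Item~\ref{it:kdm}, a separation for those cases would need a different oracle. We also do not know whether collision-resistant hashing can be added to the primitives of Theorem~\ref{th:main}.

\paragraph{Related Work.}
The closest results are those of Haitner and Holenstein~\cite{HH09}. They exclude fully black-box reductions to one-way or trapdoor permutations when the adversary obtains encryptions of $h(k)$, for $h$ in a family of $\mathit{poly}(n)$-wise independent hash functions. They also exclude reductions to essentially any assumption which handle arbitrary functions of the key and treat those functions as black boxes. Neither result applies when the plaintexts are just keys. Hajiabadi and Kapron~\cite{HK17} separate \emph{seed}-circular security from semantic security, and treat ordinary circular security for a restricted class of constructions. Rothblum~\cite{Rot13} and Goyal, Koppula and Waters~\cite{GKW17}, among others, study the different question of whether a semantically secure scheme must \emph{itself} be circular secure.

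On the positive side, the class of admissible functions of the keys can be enlarged by general transformations~\cite{BHHI10,App11,KM20}. Waters and Wichs~\cite{WW23} go further, and obtain security for arbitrarily many keys from one-key circular-secure bit encryption and public-key encryption. Their argument relies on garbled circuits, and hence on the code of the one-key scheme. Both of their hypotheses hold relative to $\Or$, so Corollary~\ref{cor:bb} shows that some non-relativizing step of this kind is necessary.

Several ingredients of our proof are borrowed. Pairing an ideal primitive with a breaker, and proving one-wayness by exchanging two inputs, go back to Simon~\cite{Sim98}. Bitansky, Degwekar and Vaikuntanathan~\cite{BDV17} use noisy thresholds and insensitivity to a randomly planted challenge in their separations. The sampling of likely queries comes from~\cite{IR89,BM09}, and the self-test which removes the sign of an advantage in Lemma~\ref{lem:kdm} is standard, see~\cite{BG11}. What is new, to our knowledge, is the definition of the breaker as the value of a planting game, together with the Rigidity Theorem.

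\begin{thebibliography}{99}
\small
\bibitem{AG99} M.~Abadi and A.~D. Gordon. A calculus for cryptographic protocols: the spi calculus. \emph{Information and Computation} 148(1), 1999.
\bibitem{AR02} M.~Abadi and P.~Rogaway. Reconciling two views of cryptography (the computational soundness of formal encryption). \emph{Journal of Cryptology} 15(2), 2002.
\bibitem{ABHS05} P.~Ad\~ao, G.~Bana, J.~Herzog and A.~Scedrov. Soundness of formal encryption in the presence of key-cycles. In \emph{ESORICS}, 2005.
\bibitem{App11} B.~Applebaum. Key-dependent message security: generic amplification and completeness. In \emph{EUROCRYPT}, 2011.
\bibitem{ACPS09} B.~Applebaum, D.~Cash, C.~Peikert and A.~Sahai. Fast cryptographic primitives and circular-secure encryption based on hard learning problems. In \emph{CRYPTO}, 2009.
\bibitem{BHHI10} B.~Barak, I.~Haitner, D.~Hofheinz and Y.~Ishai. Bounded key-dependent message security. In \emph{EUROCRYPT}, 2010.
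\bibitem{BM09} B.~Barak and M.~Mahmoody-Ghidary. Merkle puzzles are optimal. In \emph{CRYPTO}, 2009.
\bibitem{BDV17} N.~Bitansky, A.~Degwekar and V.~Vaikuntanathan. Structure vs.\ hardness through the obfuscation lens. In \emph{CRYPTO}, 2017.
\bibitem{BRS02} J.~Black, P.~Rogaway and T.~Shrimpton. Encryption-scheme security in the presence of key-dependent messages. In \emph{SAC}, 2002.
\bibitem{BHHO08} D.~Boneh, S.~Halevi, M.~Hamburg and R.~Ostrovsky. Circular-secure encryption from decision Diffie--Hellman. In \emph{CRYPTO}, 2008.
\bibitem{BG11} Z.~Brakerski and O.~Goldreich. From absolute distinguishability to positive distinguishability. In \emph{Studies in Complexity and Cryptography}, Springer, 2011.
\bibitem{CL01} J.~Camenisch and A.~Lysyanskaya. An efficient system for non-transferable anonymous credentials with optional anonymity revocation. In \emph{EUROCRYPT}, 2001.
\bibitem{DG22} U.~Dal Lago and G.~Giusti. On session typing, probabilistic polynomial time, and cryptographic experiments (long version). arXiv, July 2022.
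\bibitem{DY83} D.~Dolev and A.~C. Yao. On the security of public key protocols. \emph{IEEE Transactions on Information Theory} 29(2), 1983.
\bibitem{DFMS26} S.~Dziembowski, G.~Fabia\'nski, D.~Micciancio and R.~Stefa\'nski. Game hopping in Lean. arXiv:2608.06261, 2026.
\bibitem{Gol01} O.~Goldreich. \emph{Foundations of Cryptography}, Volumes I and II. Cambridge University Press, 2001 and 2004.
\bibitem{GKW17} R.~Goyal, V.~Koppula and B.~Waters. Separating IND-CPA and circular security for unbounded length key cycles. In \emph{PKC}, 2017.
\bibitem{HH09} I.~Haitner and T.~Holenstein. On the (im)possibility of key dependent encryption. In \emph{TCC}, 2009.
\bibitem{HK17} M.~Hajiabadi and B.~M. Kapron. Toward fine-grained blackbox separations between semantic and circular-security notions. In \emph{EUROCRYPT}, 2017.
\bibitem{IR89} R.~Impagliazzo and S.~Rudich. Limits on the provable consequences of one-way permutations. In \emph{STOC}, 1989.
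\bibitem{KM20} F.~Kitagawa and T.~Matsuda. Circular security is complete for KDM security. In \emph{ASIACRYPT}, 2020.
\bibitem{MRST06} J.~C. Mitchell, A.~Ramanathan, A.~Scedrov and V.~Teague. A probabilistic polynomial-time process calculus for the analysis of cryptographic protocols. \emph{Theoretical Computer Science} 353, 2006.
\bibitem{RTV04} O.~Reingold, L.~Trevisan and S.~Vadhan. Notions of reducibility between cryptographic primitives. In \emph{TCC}, 2004.
\bibitem{Rot13} R.~D. Rothblum. On the circular security of bit-encryption. In \emph{TCC}, 2013.
\bibitem{Sim98} D.~R. Simon. Finding collisions on a one-way street: can secure hash functions be based on general assumptions? In \emph{EUROCRYPT}, 1998.
\bibitem{WW23} B.~Waters and D.~Wichs. Universal amplification of KDM security: from 1-key circular to multi-key KDM. In \emph{CRYPTO}, 2023.
\end{thebibliography}

\end{document}
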